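\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cbar}{\widehat{\mathbb{C}}}
\newcommand{\g}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{A topological characterization of semihyperbolic rational maps}
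\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when an expanding branched covering of the sphere with
non-recurrent critical points is conjugate to a rational map. The
postcritical set may be infinite. Latt\`es maps aside, this happens
if and only if lifting by some iterate strictly decreases the squared
length of Jordan curves, where length is measured at a fixed scale
and each lift is weighted by the inverse of its degree.
\end{abstract}

\tableofcontents

\section{Introduction}

A combinatorial classification of rational maps has two halves: one
attaches a topological model to each map, and one decides which
models occur. For postcritically finite maps, models come from Jordan
curves or graphs that are invariant under an iterate. These were
constructed in \cite{BM,CFP} when the Julia set is the sphere, by
Gao, Ha\"{\i}ssinsky, Meyer and Zeng \cite{GHMZ} when it is a
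Sierpi\'nski carpet, and in \cite{CGZ} in the remaining cases. The
second half is Thurston's theorem \cite{DH}.

\begin{theorem}\label{thm:thurston}
A postcritically finite branched covering of the sphere with
hyperbolic orbifold is equivalent to a rational map if and only if
the Thurston matrix of every invariant multicurve has spectral radius
less than $1$.
\end{theorem}

This has been extended to critical orbits that converge to attracting
or parabolic cycles \cite{CT1,ZJ,CT2}, and to certain maps with
Siegel disks \cite{Zh}. D.~Thurston \cite{Th} recast it, for
hyperbolic postcritically finite maps, as an inequality that
certifies rationality. Infinite critical orbits in the Julia set are
much less understood, except for polynomials \cite{Ki}. For expanding
maps of the sphere, Ha\"{\i}ssinsky and Pilgrim \cite{HP} showed that
rationality amounts to a quasisymmetric uniformization problem, or to
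bounds on combinatorial moduli at all scales in the spirit of
\cite{Ca,Ha}. This is the dynamical counterpart of Cannon's
conjecture, of which a proof was recently announced \cite{OAI}. For
maps there are genuine obstructions, and the problem is to describe
them through the lifts of curves, as Theorem~\ref{thm:thurston} does.
We give such a description for all maps with non-recurrent critical
points.

Identify $S^2$ with $\cbar$ and endow it with the spherical metric.
Let $f\colon S^2\to S^2$ be a branched covering of degree $d\ge2$.
Denote by $V_n$ the set of critical values of $f^n$, and by
$U_n(x,t)$ the component of $f^{-n}(B(f^n(x),t))$ that contains $x$.

\begin{definition}\label{def:exp}
The map $f$ is \emph{expanding} if there are $\de_0>0$ and an open
set $A\ne S^2$, possibly empty, such that
\begin{itemize}
\item $f(\overline A)\subset A$ and $f$ is holomorphic on $A$;
\item with $K=S^2\setminus A$, we have $\diam U_n(x,\de_0)\to0$ as
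$n\to\infty$, uniformly in $x\in f^{-n}(K)$.
\end{itemize}
It is \emph{semihyperbolic} if, moreover, the degrees of $f^n$ on
these sets $U_n(x,\de_0)$ are bounded. We put $J=\bigcap_nf^{-n}(K)$.
\end{definition}

A rational map with no parabolic cycle and no recurrent critical
point in its Julia set is semihyperbolic, with $A$ a small
neighborhood of the attracting cycles \cite{CJY}. This includes all
postcritically finite, hyperbolic and Misiurewicz maps. The
topologically coarse expanding conformal maps of the sphere \cite{HP}
are semihyperbolic with $A=\emptyset$.

Fix a scale $\de>0$. The \emph{length} $\ell(\g)$ of a path or closed
curve $\g$ is the largest number of non-overlapping subpaths of $\g$
of diameter at least $\de$. Our main result is

\begin{theorem}\label{thm:main}
Let $f$ be a semihyperbolic branched covering that is not conjugate
to a Latt\`es map. For every sufficiently small $\de>0$ the following
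are equivalent.
\begin{enumerate}
\item[(i)] $f$ is topologically conjugate to a rational map.
\item[(ii)] There are $k\ge1$ and $\theta<1$ such that every Jordan
curve $\g\subset K\setminus V_k$ satisfies
\begin{equation}\label{eq:main}
\sum_{\g'}\frac{\ell(\g')^2}{\deg(f^k\colon\g'\to\g)}
\le\theta\,\ell(\g)^2,
\end{equation}
where $\g'$ runs over the components of $f^{-k}(\g)$.
\item[(iii)] There are $p<2$ and $C>0$ such that, for every $k\ge1$,
every arc $\g\subset\inte K\setminus V_k$ has at most
$C(1+\ell(\g))^p$ lifts by $f^k$ of diameter at least $\de$.
\end{enumerate}
\end{theorem}

Inequality \eqref{eq:main} can be iterated, so it forces the left
side to tend to $0$ along iterates for every fixed curve. A Thurston
obstruction prevents this. Thus the classical obstructions are
violations of (ii) by curves of bounded length, and what
Theorem~\ref{thm:main} adds is that the curves may get longer as $k$
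grows. Some change is unavoidable: when the closure of the
postcritical set is connected, its complement contains no essential
curve at all. The exception is needed too, as the closed geodesics of
a flexible Latt\`es map violate (ii). The proof shows that (ii) can
always be certified using one iterate and paths of bounded length;
see Lemma~\ref{lem:bounded}.

The realization half of the theorem tolerates recurrent critical
points. The next statement applies, for instance, under the
topological Collet--Eckmann condition \cite{PR}.

\begin{theorem}\label{thm:real}
Let $f$ be expanding. Assume there is $D_0$ such that, for every
$x\in J$, the degree of $f^n$ on $U_n(x,\de_0)$ is at most $D_0$ for
infinitely many $n$. If $\de$ is sufficiently small and
\textup{(ii)} or \textup{(iii)} holds, then $f$ is topologically
conjugate to a rational map.
\end{theorem}

\begin{corollary}\label{cor:dim}
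Let $f$ be expanding and satisfy the degree assumption of
Theorem~\ref{thm:real}. Suppose there are a metric $\varrho$ inducing
the topology of $S^2$ and a number $q<2$ such that
\[
\sup_{n\ge1,\ y\in K}\ \sum_{x\in f^{-n}(y)}
\bigl(\diam_\varrho U_n(x,\de_0)\bigr)^q<\infty .
\]
Then $f$ is topologically conjugate to a rational map. This applies
in particular if these diameters are $O(\Lambda^{-n})$ with
$\Lambda^2>d$.
\end{corollary}

\begin{remark}
Condition (ii) is close in spirit to the criterion of \cite{Th}, which
compares extremal lengths of curves on graphs. The exponent in (iii)
is modelled on the critical exponent of a contracting self-similar
group. Matte Bon, Nekrashevych and Zheng \cite{MNZ} bound the latter
by the conformal dimension, which essentially gives
(i)$\Rightarrow$(iii) for postcritically finite maps with non-empty
Fatou set. Our proofs do not use Theorem~\ref{thm:thurston} or
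Teichm\"uller theory. We do not treat parabolic cycles, and we prove
necessity only for semihyperbolic maps.
\end{remark}

\subsection{Outline}
We pull back the standard complex structure by $f^n$ and measure how
degenerate the result is by the modulus $W$ of the family of paths of
definite diameter. The main estimate is Proposition~\ref{prop:key}: a
bound on the number of large lifts of each arc gives a bound on $W$
after pulling back. It loses only the number of critical values and
the logarithm of the degree, that is, a factor $k^2$ for $f^k$.
Condition (iii) gains a factor exponential in $k$
(Section~\ref{sec:length}). So $W$ stays bounded, and a limit of the
uniformizing maps leads to a conjugacy (Section~\ref{sec:real}). The
converse is proved in Section~\ref{sec:nec}. When the Julia set is
the sphere, it rests on the fact that a path cannot be straight in
all linearizing coordinates, unless the map is a Latt\`es map.

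\subsection{Notation}
Balls $B(x,r)$ and diameters are spherical, except in the domain of a
logarithmic or linearizing coordinate. We write $a\lesssim b$ if
$a\le Cb$ for a constant $C$, and $a\asymp b$ if
$a\lesssim b\lesssim a$. A \emph{conformal metric} $\rho$ is a
non-negative Borel multiple of the spherical length element. It is
\emph{admissible} for a family of paths if $\len_\rho\ge1$ for each
rectifiable member. The \emph{modulus} of the family is the infimum
of $\area(\rho)$ over admissible metrics.

\section{Expanding branched coverings}

\subsection{Shrinking}
From now on $f$ is expanding. Note that $f^{-1}(K)\subset\inte K$ and
$V_{k+l}=V_k\cup f^k(V_l)$. In particular $\#V_k\le(2d-2)k$. We use
two elementary facts about connected sets $E\subset S^2$, valid for
each $\ep>0$.
\begin{enumerate}
\item[(E1)] If $n$ is large enough, then $\diam E<\ep$ whenever
$f^n(E)$ meets $K$ and has diameter less than $\de_0$.
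\item[(E2)] For each $n$ there is $\ep'>0$ such that
$\diam f^n(E)<\ep'$ implies $\diam E<\ep$.
\end{enumerate}
After decreasing $\de_0$, we may therefore assume that all the sets
$U_n(x,\de_0)$ with $n\ge0$ and $f^n(x)\in K$ have diameter less than
$1$ and contain at most one critical value of $f$. By induction on
$n$ they are simply connected. We fix such a $\de_0<1$.
\emph{Sufficiently small} will mean $\de\le\de_0/10$.

\subsection{Pulling back the complex structure}
By the uniformization theorem, there is a unique
orientation-preserving homeomorphism $\vp_n\colon S^2\to\cbar$ fixing
$0,1,\infty$ such that $f^n\circ\vp_n^{-1}$ is rational.

\begin{lemma}\label{lem:pull}
The maps $\vp_n\circ f^k\circ\vp_{n+k}^{-1}$ are rational. For
$n\ge m$, the map $\vp_n\circ\vp_m^{-1}$ is conformal on
$\vp_m(f^{-m}(A))$.
\end{lemma}

\begin{proof}
Both maps are continuous, and both become holomorphic when followed
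by the non-constant rational map $f^n\circ\vp_n^{-1}$.
\end{proof}

\subsection{Distortion}
A set of homeomorphisms is called compact if it is so for uniform
convergence of the maps and of their inverses.

\begin{lemma}\label{lem:dist}
Let $\mathcal K$ be a compact set of homeomorphisms $S^2\to\cbar$ and
let $D_0\ge1$. There are functions
$a,b\colon(0,\de_0/2]\to(0,\infty)$, with $b(t)\to0$ as $t\to0$, that
have the following property. Let $\Phi,\widetilde\Phi\in\mathcal K$
be such that $\widetilde\Phi\circ f^n\circ\Phi^{-1}$ is rational.
Suppose that $f^n(x)\in K$ and that $f^n$ has degree at most $D_0$ on
$U_n(x,\de_0)$. Then
\[
B(\Phi(x),a(t)r)\subset\Phi(U_n(x,t))\subset B(\Phi(x),b(t)r),
\]
where $r=\dist\bigl(\Phi(x),\partial\Phi(U_n(x,\de_0))\bigr)$.
\end{lemma}

\begin{proof}
Put $y=f^n(x)$. The rational map is proper, of degree at most $D_0$,
from $U=\Phi(U_n(x,\de_0))$ to $V=\widetilde\Phi(B(y,\de_0))$. Both
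domains are simply connected and omit a ball of definite radius. By
compactness, $\widetilde\Phi(B(y,t))$ lies between two hyperbolic
balls of $V$ centered at $\widetilde\Phi(y)$, whose radii depend only
on $t$ and tend to $0$ with $t$. Under a proper map of degree at most
$D_0$ between simply connected domains, each component of the
preimage of a hyperbolic ball of radius $s$ has hyperbolic diameter
at most $C(D_0,s)$, and $C(D_0,s)\to0$ as $s\to0$
\cite[Lemma~2.1]{ST}. Together with the Schwarz lemma, this places
$\Phi(U_n(x,t))$ between two hyperbolic balls of $U$ of the same
kind. Koebe's theorem converts these into spherical balls.
\end{proof}

\section{Lengths of curves and of their lifts}\label{sec:length}

A \emph{piece} is a path of diameter less than $\de$. A lift is
\emph{large} if its diameter is at least $\de$.

A path or closed curve $\g$ is a concatenation of $2\ell(\g)+1$
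pieces. Indeed, cut off shortest initial subpaths of diameter $\de$
as long as possible. There are at most $\ell(\g)$ of them, each
splits into two pieces, and the remainder is a piece. Conversely, a
concatenation of $L$ pieces has length at most $L$, since a subpath
of diameter at least $\de$ has a cut point in its interior.

\begin{lemma}\label{lem:23}
Condition \textup{(ii)} implies condition \textup{(iii)}.
\end{lemma}

\begin{proof}
Let \eqref{eq:main} hold for $f^{k_0}$ with $0<\theta<1$. Degrees
multiply, and the lifts by $f^{k_0}$ of a curve in
$K\setminus V_{jk_0}$ lie in $K\setminus V_{(j-1)k_0}$. So
\eqref{eq:main} holds for $f^{jk_0}$ with constant $\theta^j$.

Let $\g\subset\inte K\setminus V_{jk_0}$ be an arc made of $L$
pieces. Together with a nearby parallel arc, it forms a Jordan curve
in $K$ that is made of $2L$ pieces and bounds a closed disk disjoint
from $V_{jk_0}$. Each lift of this curve has degree $1$ and contains
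one lift of $\g$. Hence $\g$ has at most $4\theta^jL^2$ large lifts
by $f^{jk_0}$.

By (E1) there is $k_1$ such that, for $i\ge k_1$, lifts by $f^i$ of
pieces in $K$ are pieces. For $k\ge k_1$ write $k=i+jk_0$ with
$k_1\le i<k_1+k_0$, and apply the above to the $d^i$ lifts by $f^i$
of an arc $\g\subset\inte K\setminus V_k$. The number $N$ of large
lifts of $\g$ by $f^k$ then satisfies
\[
N\lesssim\theta^{k/k_0}(1+\ell(\g))^2
\qquad\text{and}\qquad N\le d^k .
\]
This is trivially true for $k<k_1$ as well. Choose $s\in(0,1)$ with
$\theta^{s/k_0}d^{1-s}\le1$. The weighted geometric mean of the two
bounds gives (iii) with $p=2s$.
\end{proof}

\begin{lemma}\label{lem:decay}
Assume \textup{(iii)}. For every $\ep>0$ there are $k\ge1$ and
$\theta>0$ with $k^2\theta<\ep$ such that each arc
$\g\subset\inte K\setminus V_k$ has at most $\theta\,\ell(\g)^2$
large lifts by $f^k$.
\end{lemma}

\begin{proof}
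We may assume $p\ge0$. Choose $k_2$ so that lifts by $f^{k_2}$ of
pieces in $K$ have diameter less than $\de/2$. Then a concatenation
of $2L$ pieces lifts to concatenations of $L$ pieces. Let $k=jk_2$
with $j\ge1$. If $\g$ has a large lift by $f^k$, it follows that
$2\ell(\g)+1>2^j$, so $2\ell(\g)\ge2^j$. The number of large lifts is
then at most
\[
C(2\ell(\g))^p\le4C\,2^{-j(2-p)}\ell(\g)^2 .
\]
Take $j$ large.
\end{proof}

The next lemma reduces (ii) to paths of bounded length.

\begin{lemma}\label{lem:bounded}
Let $\varrho$ be a metric on $S^2$ for which every set of spherical
diameter at least $\de/2$ has $\varrho$-diameter at least $1$.
Suppose there are $k,L\ge1$ such that, for every concatenation
$\g\subset K\setminus V_k$ of $L$ pieces, the lifts $\g'$ of $\g$ by
$f^k$ satisfy
\[
\diam\g'<\de/4\qquad\text{and}\qquad
\sum_{\g'}(\diam_\varrho\g')^2\le L^2/10 .
\]
Then \textup{(ii)} holds.
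\end{lemma}

\begin{proof}
Let $\g\subset K\setminus V_k$ be a Jordan curve. Let $\beta$ be the
path that runs $N$ times around $\g$, where $N$ is a multiple of $L$
and of the degrees of all components of $f^{-k}(\g)$. If
$\ell(\g)=0$, then $\beta$ is a piece, so all these components have
length $0$ and \eqref{eq:main} holds. Assume $\ell(\g)\ge1$. Cut
$\beta$ into $n=N(2\ell(\g)+1)/L$ paths $\beta_1,\dots,\beta_n$ of
$L$ pieces each.

Consider a lift $\beta'=\beta_1'\cdots\beta_n'$. In a subpath of
diameter at least $\de$, the $\beta_i'$ that it contains entirely
form a path of diameter at least $\de/2$. Hence
$\ell(\beta')\le\sum_i\diam_\varrho\beta_i'$. By the Cauchy--Schwarz
inequality,
\[
\sum_{\beta'}\ell(\beta')^2
\le n\sum_i\sum_{\beta'}(\diam_\varrho\beta_i')^2
\le\frac{n^2L^2}{10}\le\frac9{10}N^2\ell(\g)^2 .
\]
A component $\g'$ of degree $e$ carries $e$ lifts of $\beta$, each of
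length at least $(N/e-1)\ell(\g')$. Dividing by $N^2$ and letting
$N\to\infty$ gives \eqref{eq:main} with $\theta=9/10$.
\end{proof}

\section{Moduli under pullback}\label{sec:key}

For a homeomorphism $\vp\colon S^2\to\cbar$ and $\ep>0$, let
$W_\ep(\vp)$ be the modulus of the family of paths $\vp(\g)$, where
$\g$ is a path in $S^2$ with $\diam\g\ge\ep$. It is finite, since
$\vp^{-1}$ is uniformly continuous, and non-increasing in $\ep$.

The following estimate involves no dynamics. Its constant does not
depend on the complex structure, however degenerate. The use of a
maximal function to count the scales with large oscillation is in the
spirit of \cite{RS}.

\begin{proposition}\label{prop:key}
Let $F\colon S^2\to S^2$ be a branched covering of degree $D$, and
let $0<\de<1/10$. Let $V$ be a finite set, with $\#V\ge3$, that
contains the critical values of $F$ and the images of two antipodal
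points. Let $\vp,\vp'\colon S^2\to\cbar$ be homeomorphisms such that
$g=\vp\circ F\circ\vp'^{-1}$ is rational. Suppose that $\rho$ is a
conformal metric such that every arc $\g\subset S^2\setminus V$ with
$\vp(\g)$ rectifiable has at most $(\len_\rho\vp(\g))^2$ large lifts
by $F$. Then
\[
W_{9\de}(\vp')\le C\,\#V\,\bigl(\log(2D)\area(\rho)+D\,\#V\bigr),
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
We may assume that $\area(\rho)<\infty$. By M\"obius invariance we
may also assume that $\infty\in\vp(V)$. Put
$V^0=\vp(V)\setminus\{\infty\}$. We build one metric for each
$v\in V^0$ and then combine them.

\smallskip\noindent\emph{Step 1: a metric in logarithmic
coordinates.}
Fix $v\in V^0$ and write $w=v+e^\zeta$. Use the norm
$\|x+iy\|=|x|+|y|$ in the $\zeta$-plane, and let $Q(\zeta,t)$ be the
closed ball of radius $t$ for this norm. It is a square whose sides
have slope $\pm1$. So each side is mapped \emph{injectively} to the
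$w$-plane, although the square itself may wrap many times around $v$.
Let $\kappa(\zeta)$ be the $\|\cdot\|$-distance from $\zeta$ to
$\{\xi:v+e^\xi\in V^0\}$.

Let $w=v+e^\zeta\notin V^0$ and $w'\in g^{-1}(w)$. For
$t<\kappa(\zeta)$ there is a unique continuous map
$\omega_{w'}\colon Q(\zeta,t)\to\cbar$ with
$g(\omega_{w'}(\xi))=v+e^\xi$ and $\omega_{w'}(\zeta)=w'$. Define
\[
r_v(w')=\sup\bigl\{t<\kappa(\zeta):
\diam\vp'^{-1}\bigl(\omega_{w'}(Q(\zeta,t))\bigr)\le8\de\bigr\}>0 .
\]
This does not depend on the choice of $\zeta$ modulo $2\pi i$. Since
$Q(\zeta,t-\|\xi-\zeta\|)\subset Q(\xi,t)$, we have
\begin{equation}\label{eq:lip}
r_v(\omega_{w'}(\xi))\le r_v(w')+\|\xi-\zeta\|
\qquad\text{whenever }\|\xi-\zeta\|<\kappa(\zeta).
\end{equation}
In particular $r_v$ is continuous. Let $\rho_v'$ be the conformal
metric on the domain of $g$ that equals $|d\zeta|/r_v$ where
$\kappa\ge1/4$, and $0$ elsewhere.

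\smallskip\noindent\emph{Step 2: the metric $5\max_v\rho_v'$ is
admissible for $W_{9\de}(\vp')$.}
Let $\beta$ be a rectifiable path with
$\diam\vp'^{-1}(\beta)\ge9\de$. Pick $w'\in\beta$ with
$w=g(w')\notin\vp(V)$, and let $v$ be a point of $V^0$ nearest to $w$
in the Euclidean metric. As $|e^\xi-1|<1$ for $|\xi|<\log2$, we have
$\kappa(\zeta)\ge\log2>1/2$. Put $r=r_v(w')\le\kappa(\zeta)$.

The path $\beta$ is not contained in $\omega_{w'}(Q(\zeta,r/2))$. So
it contains the image under $\omega_{w'}$ of a path in $Q(\zeta,r/2)$
from the center to the boundary. On this square $\kappa\ge1/4$, and
$r_v\circ\omega_{w'}\le3r/2$ by \eqref{eq:lip}. The path has
Euclidean length at least $r/(2\sqrt2)$. Therefore
$\len_{\rho_v'}\beta\ge1/(3\sqrt2)>1/5$.

\smallskip\noindent\emph{Step 3: counting small radii.}
Fix $v$ again. Let $\rho_v$ be the density of $\rho$ in the
coordinate $\zeta$. It is a function on the cylinder
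$\mathcal C=\C/2\pi i\Z$, and
$\|\rho_v\|_{L^2(\mathcal C)}^2=\area(\rho)$. Let $M(\zeta)$ be the
supremum of the averages of $\rho_v$ over the squares $Q(\zeta,t)$,
$t>0$. It is bounded by twice the composition of the one-dimensional
Hardy--Littlewood maximal operators on the line and on the circle,
applied to $\rho_v$. Hence
\begin{equation}\label{eq:HL}
\|M\|_{L^2(\mathcal C)}^2\lesssim\area(\rho).
\end{equation}

\begin{claim*}
If $t<\kappa(\zeta)/2$, then at most $(12\,tM(\zeta))^2$ points
$w'\in g^{-1}(w)$ satisfy $r_v(w')<t$.
\end{claim*}

By Fubini's theorem,
\[
\int_t^{2t}\len_{\rho_v}\partial Q(\zeta,s)\,ds
\le\sqrt2\int_{Q(\zeta,2t)}\rho_v\le8\sqrt2\,t^2M(\zeta).
\]
So we can choose $s\in(t,2t)$ such that the boundary of
$Q=Q(\zeta,s)$ has $\rho_v$-length at most $12\,tM(\zeta)$.

Suppose $r_v(w')<t$, and put $G=\vp'^{-1}\circ\omega_{w'}$. Then
$\diam G(Q)>8\de$. We check that $\diam G(\partial Q)>4\de$.
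Otherwise $G(\partial Q)$ lies in a closed ball $B$ of radius $4\de$.
Since $G$ is open on the interior of $Q$, the set $G(Q)\setminus B$
is open and closed in the connected set $S^2\setminus B$. But $G$
omits $F^{-1}(V)$, which contains two antipodal points, one of them
outside $B$. Thus $G(Q)\subset B$, a contradiction.

It follows that $G$ maps one of the four sides of $Q$ to a large lift
of the corresponding arc in $S^2\setminus V$. Distinct points $w'$
give distinct lifts of each side. By hypothesis, the number of such
$w'$ is at most the sum of the squares of the $\rho_v$-lengths of the
four sides. This proves the claim.

\smallskip\noindent\emph{Step 4: the area.}
List the values $r_v(w')$, $w'\in g^{-1}(w)$, that are less than
$\kappa(\zeta)/2$ as $r_1\le r_2\le\cdots$. There are at most $D$ of
them, and $j\le144\,r_j^2M(\zeta)^2$ by the claim. Therefore
\[
\sum_{w'\in g^{-1}(w)}\frac1{r_v(w')^2}
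\le144\,(1+\log D)\,M(\zeta)^2+\frac{4D}{\kappa(\zeta)^2}.
\]
The area of $\rho_v'$ is the integral of the left side over
$\{\kappa\ge1/4\}\subset\mathcal C$. On $\mathcal C$, the function
$\kappa$ is the distance to a set of fewer than $\#V$ points, and the
inverse square of the distance to a point is integrable away from
that point. So the integral of $\kappa^{-2}$ over $\{\kappa\ge1/4\}$
is $O(\#V)$. With \eqref{eq:HL} we get
\[
\area(\rho_v')\lesssim\log(2D)\area(\rho)+D\,\#V .
\]
Summing over $v\in V^0$ and using Step 2 completes the proof.
\end{proof}

\section{Realization}\label{sec:real}

In this section we prove Theorem~\ref{thm:real}. By
Lemma~\ref{lem:23} we may assume (iii). The first step does not use
the assumption on degrees.

\begin{proposition}\label{prop:W}
If $f$ is expanding and satisfies \textup{(iii)}, then
$\sup_nW_\ep(\vp_n)<\infty$ for every $\ep>0$.
\end{proposition}

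\begin{proof}
We first compare scales. Given $\ep$, take $j\ge1$ as in (E1). A path
$\g$ of diameter at least $\ep$ then satisfies
$\diam f^j(\g)\ge\de_0$ or $\g\subset f^{-j}(A)$. For the first
family, pull back an admissible metric by the rational map
$\vp_n\circ f^j\circ\vp_{n+j}^{-1}$. For the second, use the
conformality in Lemma~\ref{lem:pull}. This gives
\begin{equation}\label{eq:scale}
W_\ep(\vp_{n+j})\le d^j\,W_{\de_0}(\vp_n)+W_\ep(\vp_j)
\qquad(n\ge0).
\end{equation}
So it suffices to bound $W_{\de_0}(\vp_n)$.

Let $k$ and $\theta$ be as in Lemma~\ref{lem:decay}, and let $n\ge1$.
Take a metric $\rho_1$ that is admissible for $W_\de(\vp_n)$ and has
area at most $W_\de(\vp_n)+1$. Then
$\ell(\g)\le\len_{\rho_1}\vp_n(\g)$. Hence an arc in
$\inte K\setminus V_k$ has at most
$\theta(\len_{\rho_1}\vp_n(\g))^2$ large lifts by $f^k$.

The other arcs meet $\overline A$. Choose $\eta>0$ smaller than the
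distance from $\overline A$ to $f^{-1}(K)$, and so small that paths
of diameter less than $\eta$ have no large lift by $f^k$; see (E2).
An arc that meets $\overline A$ and has a large lift contains a
subarc in $f^{-1}(A)$ of diameter at least $\eta$. By
Lemma~\ref{lem:pull}, the images under $\vp_n$ of these subarcs have
an admissible metric $\rho_0$ of area at most $W_\eta(\vp_1)+1$. This
bound does not depend on $n$. If $A=\emptyset$, put $\rho_0=0$.

The metric $\rho=\max\{\theta^{1/2}\rho_1,\,d^{k/2}\rho_0\}$ thus
satisfies the hypothesis of Proposition~\ref{prop:key} with $F=f^k$,
$\vp=\vp_n$, $\vp'=\vp_{n+k}$, and a set $V\supset V_k$ of at most
$(2d-2)k+3$ points. Since $9\de\le\de_0$, we obtain
\[
W_{\de_0}(\vp_{n+k})\le C_1k^2\theta\,W_\de(\vp_n)+C_2\qquad(n\ge1),
\]
where $C_1$ depends only on $d$, and $C_2$ is independent of $n$.

Now let $j$ be the integer in \eqref{eq:scale} for $\ep=\de$. By
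Lemma~\ref{lem:decay} we can arrange that $C_1k^2\theta d^j\le1/2$.
Then
\[
W_{\de_0}(\vp_{n+j+k})\le\tfrac12W_{\de_0}(\vp_n)+C_3\qquad(n\ge0),
\]
and the sequence $W_{\de_0}(\vp_n)$ is bounded.
\end{proof}

It remains to pass from bounded moduli to a conjugacy. This follows a
familiar route; compare \cite{HP,BM}. We call $m$ a \emph{good time}
for $x\in J$ if $f^m$ has degree at most $D_0$ on $U_m(x,\de_0)$.

\begin{lemma}\label{lem:compact}
The closure $\mathcal K$ of $\{\vp_n\}$ is a compact set of
homeomorphisms.
\end{lemma}

\begin{proof}
We show that $\{\vp_n^{-1}\}$ and $\{\vp_n\}$ are equicontinuous.

Suppose that $\vp_n^{-1}(B(w,r))$ has diameter at least
$\ep\in(0,1)$. For $r<s<1/2$, the disk $B(w,s)$ omits two of the
points $0,1,\infty$. So both domains bounded by
$\vp_n^{-1}(\partial B(w,s))$ have diameter at least $\ep$, and this
curve has diameter at least $\ep/3$. These circles form a family of
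modulus $\gtrsim\log(1/2r)$. By Proposition~\ref{prop:W}, $r$ is
bounded below in terms of $\ep$. Thus $\{\vp_n^{-1}\}$ is
equicontinuous.

Next let $x\in J$ and $W=1+\sup_nW_\de(\vp_n)$. Given $N$, choose
good times $m_1<\dots<m_N$ with
$U_{m_{i+1}}(x,\de_0)\subset U_{m_i}(x,\de_0/2)$. Let $n\ge m_N$. A
path from $U=U_{m_N}(x,\de_0/2)$ to $E=S^2\setminus U_{m_1}(x,\de_0)$
crosses each of the disjoint shells
$U_{m_i}(x,\de_0)\setminus U_{m_i}(x,\de_0/2)$. The image of the
crossing under $f^{m_i}$ has diameter at least $\de$. Pull back to
the $i$-th shell an admissible metric for $W_\de(\vp_{n-m_i})$ of
area at most $W$. The result has area at most $D_0W$. The average of
these $N$ metrics shows that the paths from $\vp_n(U)$ to $\vp_n(E)$
have modulus at most $D_0W/N$.

The continuum $\vp_n(E)$ contains two of the points $0,1,\infty$. The
paths joining two connected sets of definite diameter in $\cbar$ have
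definite modulus. Hence $\diam\vp_n(U)$ is small when $N$ is large,
uniformly in $n\ge m_N$. So $\{\vp_n\}$ is equicontinuous at $x$.

If $x\notin J$, then $x\in f^{-m}(A)$ for some $m$. The same argument
applies with a round annulus of large modulus around $\vp_m(x)$, on
which $\vp_n\circ\vp_m^{-1}$ is conformal for all $n\ge m$.
\end{proof}

We use two known results. First, a homeomorphism $h$ of the plane is
quasiconformal, with constant depending only on $H$, if at every
point $z$
\[
\liminf_{r\to0}
\frac{\sup_{|w-z|\le r}|h(w)-h(z)|}{\inf_{|w-z|\ge r}|h(w)-h(z)|}
\le H ;
\]
see Heinonen and Koskela \cite{HK}. Second, a self-map of $\cbar$
whose iterates are quasiregular with a common constant is
quasiconformally conjugate to a rational map; see Sullivan \cite{Su}
and Hinkkanen \cite{Hi}.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
By Lemma~\ref{lem:compact} and a diagonal argument, there are
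$n_i\to\infty$ such that $\vp_{n_i-j}\to\Phi_j\in\mathcal K$ for
every $j\ge0$. The maps $\Phi_{j+m}\circ f^m\circ\Phi_j^{-1}$ are
uniform limits of rational maps, hence rational.

We claim that the maps $h_j=\Phi_j\circ\Phi_0^{-1}$, which fix
$\infty$, are uniformly quasiconformal. Off $\Phi_0(J)$ they are
conformal, by Lemma~\ref{lem:pull}. Let $x\in J$ and let $m$ be a
good time for $x$. Apply Lemma~\ref{lem:dist} to $\Phi_0$ and to
$\Phi_j$, and call the two radii $r_0$ and $r_j$. Put $t_0=\de_0/2$
and fix $t$ with $b(t)\le a(t_0)$. The ball
$B=B(\Phi_0(x),a(t_0)r_0)$ satisfies
\[
\Phi_0(U_m(x,t))\subset B\subset\Phi_0(U_m(x,t_0)).
\]
Consequently
\[
B(\Phi_j(x),a(t)r_j)\subset h_j(B)\subset B(\Phi_j(x),b(t_0)r_j).
\]
Both radii tend to $0$ as $m\to\infty$ through good times, and the
ratio $b(t_0)/a(t)$ does not depend on $x$, $m$ or $j$. The claim
follows from \cite{HK}.

Finally put $G=\Phi_0\circ f\circ\Phi_0^{-1}$. Then
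$G^j=h_j^{-1}\circ(\Phi_j\circ f^j\circ\Phi_0^{-1})$ is a rational
map followed by a uniformly quasiconformal one. So $G$ is conjugate
to a rational map, and so is $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
We may assume $q\ge1$. Let $\g\subset K\setminus V_k$ be an arc made
of $L=2\ell(\g)+1$ pieces. A piece starting at $y$ has one lift by
$f^k$ starting at each $x\in f^{-k}(y)$, and this lift lies in
$U_k(x,\de_0)$. By H\"older's inequality, the lifts $\g'$ of $\g$
satisfy $\sum_{\g'}(\diam_\varrho\g')^q\lesssim L^q$. Large lifts
have $\varrho$-diameter bounded below, so (iii) holds with $p=q$.
For the last assertion choose $q<2$ with $\Lambda^q\ge d$.
\end{proof}

\section{Lifts of paths by rational maps}\label{sec:nec}

We now prove that (i) implies (ii). Throughout, $f$ is
semihyperbolic, and $h\colon S^2\to\cbar$ is a homeomorphism such
that $R=h\circ f\circ h^{-1}$ is rational and not a Latt\`es map.

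For $x\in J$ the sets $U_n(x,\de_0)$ shrink to $x$ and are mapped
onto balls of radius $\de_0$. So the iterates of $f$ are not
equicontinuous at $x$. On $h(A)$ the iterates of $R$ are normal, by
Montel's theorem. Hence $h(J)$ is the Julia set of $R$, and $R$ is
semihyperbolic in the sense of \cite{CJY}. In particular $R$ has no
recurrent critical point in its Julia set. If $A\neq\emptyset$, then
$h(J)\ne\cbar$, and so $h(J)$ has zero area \cite{Ur}.

Write $|E|=\diam h(E)$ for $E\subset S^2$. For a path
$\g\subset S^2\setminus V_k$ put
\[
D_k(\g)=\sum_{\g'}|\g'|^2 ,
\]
the sum being taken over the $d^k$ lifts of $\g$ by $f^k$.

\begin{lemma}\label{lem:area}
\begin{enumerate}
\item[(a)] There is $C_0$ such that $D_k(\si)\le C_0$ for all $k$ and
all pieces $\si\subset K\setminus V_k$.
\item[(b)] If $A\ne\emptyset$, the supremum of $D_k(\si)$ over these
pieces tends to $0$ as $k\to\infty$.
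\item[(c)] If $A=\emptyset$, then for each $\eta>0$ there is $c>0$
such that $D_k(\si)\ge c$ for all $k$ and all paths
$\si\subset S^2\setminus V_k$ with $\diam\si\ge\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:dist} with $\Phi=\widetilde\Phi=h$, and let
$r_k(x)$ be the radius associated with $U_k(x,\de_0)$. For $y\in K$
put $s_k(y)=\sum_{x\in f^{-k}(y)}r_k(x)^2$. The sets $U_k(x,t)$,
$x\in f^{-k}(y)$, cover $f^{-k}(B(y,t))$ with bounded multiplicity.
So for each fixed $t\le\de_0/2$,
\begin{equation}\label{eq:sk}
s_k(y)\asymp\area h\bigl(f^{-k}(B(y,t))\bigr),
\end{equation}
uniformly in $k$ and $y$. The lift starting at $x$ of a piece $\si$
starting at $y$ lies in $U_k(x,\de_0/2)$. Hence
$D_k(\si)\lesssim s_k(y)\lesssim1$, which is (a).

For (b), take $t\le\dist(K,f(\overline A))$. Then
$f^{-k}(B(y,t))\subset f^{-(k-1)}(K)$. These compact sets decrease to
$J$, and $h(J)$ has zero area.

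For (c), note that $B(y,\de_0/4)\subset B(y',\de_0/2)$ if
$\dist(y,y')<\de_0/4$. So \eqref{eq:sk} gives
$s_k(y)\lesssim s_k(y')$ for such pairs, and by chaining for all
pairs. Finitely many balls $B(y,\de_0/2)$ cover $S^2$, hence
$s_k(y)\gtrsim1$ for all $y$. A path $\si$ of diameter at least
$\eta$ starting at $y$ leaves $B(y,t)$, where
$t=\min\{\eta/3,\de_0/2\}$. Its lift starting at $x$ leaves
$U_k(x,t)$. Thus $D_k(\si)\ge a(t)^2s_k(y)$.
\end{proof}

For the next two lemmas assume $A=\emptyset$, so that the Julia set
of $R$ is the sphere. Every non-empty open set is then mapped onto
$\cbar$ by all high iterates. So a closed forward invariant set is
either $\cbar$ or nowhere dense. As no critical point is recurrent,
the closure $P$ of the postcritical set of $R$ is nowhere dense. It
has at least three points, since $R$ is not conjugate to $z^{\pm d}$.

Choose a repelling periodic point $z_*\notin P$, of period $q$ and
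multiplier $\la$. Let $\Theta\colon\C\to\cbar$ be its Poincar\'e
function:
\[
\Theta(0)=z_*,\qquad\Theta'(0)\ne0,\qquad
\Theta(\la z)=R^q(\Theta(z)).
\]
It is surjective. Fix a disk $\Delta$ centered at $0$ on which
$\Theta$ is injective, so small that $\Theta(\Delta)\cap P=\emptyset$
and $\diam h^{-1}(\Theta(\Delta))<\de_0$. All inverse branches of all
iterates of $R$ are defined on $\Theta(\Delta)$.

The following argument goes back to Ritt \cite{Ri}; see also
\cite{EvS}.

\begin{lemma}\label{lem:deck}
There is a non-affine univalent map $T\colon\Delta\to\C$ with
$\Theta\circ T=\Theta$.
\end{lemma}

\begin{proof}
Suppose $z\in\Delta$, $\zeta\in\C$ and $\Theta(\zeta)=\Theta(z)$. Let
$\psi$ be the branch of $R^{-qn}$ on $\Theta(\Delta)$ that sends
$\Theta(z)$ to $\Theta(\la^{-n}\zeta)$. For large $n$ its image lies
in $\Theta(\Delta)$, by (E1). Then
$T=\la^n(\Theta|_\Delta)^{-1}\circ\psi\circ\Theta$ is univalent on
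$\Delta$, with $T(z)=\zeta$ and $\Theta\circ T=\Theta$.

Assume that all these maps are affine. The group $\Gamma$ of affine
maps that preserve $\Theta$ is a discrete group of isometries, since
$\Theta$ is not constant. By assumption it is transitive on each
fiber over $\Theta(\Delta)$. So the induced map $\C/\Gamma\to\cbar$
takes each value in $\Theta(\Delta)$ exactly once. The quotient
$\C/\Gamma$ is a compact Riemann surface with at most two punctures.
By Picard's theorem the induced map extends over the punctures, and
the extension has degree $1$. As $\Theta$ is onto, there is no
puncture. Hence the translations in $\Gamma$ form a lattice. The
functional equation shows that multiplication by $\la$ maps this
lattice into itself. So $R^q$ is a Latt\`es map, and therefore so is
$R$ \cite{Mi}. This is a contradiction.
\end{proof}

If a path $\g$ is cut into four consecutive paths $\g_1,\dots,\g_4$,
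then $D_k(\g)\le4\sum_iD_k(\g_i)$ by the triangle inequality. The
point is that the constant $4$ can be improved.

\begin{lemma}\label{lem:gain}
For each $\eta>0$ there are $c>0$ and $k_3$ with the following
property. Let $k\ge k_3$, and let $\si\subset S^2\setminus V_k$ be a
piece with $\diam\si\ge\eta$, cut into four consecutive paths
$\si_1,\dots,\si_4$. Then
\[
(1+c)\,D_k(\si)\le4\sum_{i=1}^4D_k(\si_i).
\]
\end{lemma}

\begin{proof}
For a path $\tau=\tau_1\tau_2\tau_3\tau_4$ in a metric space, define
the \emph{defect}
\[
E(\tau)=4\sum_i(\diam\tau_i)^2-(\diam\tau)^2\ge0 .
\]
By Lemma~\ref{lem:deck} there are a closed disk
$\Delta_0\subset\Delta$ and a number $u\ne0$ such that
$|T''-u|\le|u|/2$ on $\Delta_0$.

\begin{claim*}
For each $\eta'>0$ there is $c_1>0$ such that every such path $\tau$
in $\Delta_0$ with $\diam\tau\ge\eta'$ satisfies
$\max\{E(\tau),E(T\circ\tau)\}\ge c_1$ in the Euclidean metric.
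\end{claim*}

Otherwise, pass to Hausdorff limits. We get compact sets
$X_1,\dots,X_4\subset\Delta_0$ and points $z_i\in X_i\cap X_{i+1}$,
such that the union has positive diameter and the defect vanishes
both for the sets $X_i$ and for the sets $T(X_i)$. Vanishing defect
means that the four diameters are equal and add up to the diameter of
the union. The latter is then attained by points $z_0\in X_1$ and
$z_4\in X_4$, and equality holds in the triangle inequality for
$z_0,\dots,z_4$. So $z_1,z_2,z_3$ form an arithmetic progression with
step $s\ne0$. Likewise $T(z_1),T(z_2),T(z_3)$ form an arithmetic
progression. But
\[
T(z_1)-2T(z_2)+T(z_3)=s^2\int_{-1}^1(1-|t|)\,T''(z_2+ts)\,dt\ne0 .
\]
This proves the claim.

Let $\Delta_1$ be the open disk concentric with $\Delta_0$ of half
the radius. Fix $m$ so large that $R^m(\Theta(\Delta_1))=\cbar$, and
that every lift $\si'$ of a piece by $f^m$ satisfies
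$|\si'|<\dist(\Theta(\Delta_1),\partial\Theta(\Delta_0))$. Then $\si$
has a lift by $f^m$ of the form $h^{-1}\circ\Theta\circ\tau$, where
$\tau$ is a path in $\Delta_0$. By uniform continuity,
$\diam\tau\ge\eta'$ for some $\eta'>0$ independent of $\si$. By the
claim, one of $\tau$ and $T\circ\tau$ has defect at least $c_1$. Call
it $\hat\tau$. It has diameter at least $\sqrt{c_1}/4$ and lies in a
fixed bounded set $X=\Delta_0\cup T(\Delta_0)$. Since
$\Theta\circ\hat\tau=\Theta\circ\tau$, the path
\[
\hat\si=h^{-1}\circ\Theta\circ(\la^{-n}\hat\tau)
\]
is a lift of $\si$ by $f^{m+qn}$.

Let $n$ be so large that $\la^{-n}X\subset\Delta$. If $\si'$ is a
lift of $\hat\si$ by any iterate, then $h\circ\si'=G(\la^{-n}\hat\tau)$
for a univalent map $G\colon\Delta\to\cbar\setminus P$. Such maps $G$
form a normal family. By Koebe's theorem, $z\mapsto G(\la^{-n}z)$
multiplies all distances in $X$ by a common factor, up to a relative
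error that tends to $0$ as $n\to\infty$, uniformly in $G$. So we can
fix $n$ and $c_2>0$, independently of $\si$, such that
$E(h\circ\si')\ge c_2|\si'|^2$ for all these lifts.

Put $k_3=m+qn$ and let $k\ge k_3$. The remaining lifts of $\si$ by
$f^k$ have non-negative defect. Therefore
\[
4\sum_iD_k(\si_i)-D_k(\si)\ge c_2\,D_{k-k_3}(\hat\si).
\]
The diameter of $\hat\si$ is bounded below, so the right side is
bounded below by Lemma~\ref{lem:area}(c). Since $D_k(\si)\le C_0$,
the lemma follows.
\end{proof}

We return to the general case. Let $S(L)$ be the upper limit, as
$k\to\infty$, of the supremum of $D_k(\g)$ over all concatenations
$\g\subset K\setminus V_k$ of $L$ pieces.

\begin{proposition}\label{prop:sub}
We have $\inf_LS(L)/L^2=0$.
\end{proposition}

\begin{proof}
If $A\ne\emptyset$, then $S(1)=0$ by Lemma~\ref{lem:area}(b). So
assume $A=\emptyset$. Choose $\eta>0$ such that $f$ maps sets of
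diameter less than $\eta$ to sets of diameter less than $\de$. Let
$c$ and $k_3$ be given by Lemma~\ref{lem:gain}.

Let $\g=\g_1\g_2\g_3\g_4$ avoid $V_k$, where each $\g_i$ is made of
$L$ pieces. If $\g$ is itself a piece, then $D_k(\g)\le C_0$.
Otherwise, follow each sequence of successive lifts of $\g$ by $f$
until it first reaches a piece. By (E1) this takes at most $j(L)$
steps, with $j(L)$ independent of $\g$. The piece $\si$ so obtained,
after $j_\si$ steps say, has diameter at least $\eta$. It inherits a
decomposition $\si=\si_1\si_2\si_3\si_4$. For $k\ge j(L)+k_3$ we have
\[
D_k(\g)=\sum_\si D_{k-j_\si}(\si),\qquad
D_k(\g_i)=\sum_\si D_{k-j_\si}(\si_i).
\]
So Lemma~\ref{lem:gain} gives $(1+c)D_k(\g)\le4\sum_iD_k(\g_i)$. We
conclude that
\[
S(4L)\le\max\Bigl\{C_0,\ \frac{16}{1+c}\,S(L)\Bigr\}.
\]
As $S(1)\le C_0$, it follows that $S(4^j)/16^j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
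Lemma~\ref{lem:23} shows that (ii) implies (iii), and
Theorem~\ref{thm:real} shows that (iii) implies (i).

Assume (i), and let $h$ be a conjugacy to a rational map, which is
not a Latt\`es map by hypothesis. Put
$\varrho(x,y)=\mu\dist(h(x),h(y))$, with $\mu$ so large that sets of
diameter at least $\de/2$ have $\varrho$-diameter at least $1$. By
Proposition~\ref{prop:sub} there is $L$ with $\mu^2S(L)<L^2/10$. For
all large $k$, every concatenation $\g\subset K\setminus V_k$ of $L$
pieces then satisfies $\mu^2D_k(\g)\le L^2/10$. By (E1), its lifts by
$f^k$ have diameter less than $\de/4$ once $k$ is large.
Lemma~\ref{lem:bounded} now gives (ii).
\end{proof}

\end{document}
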